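\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uL}{\underline{L}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title[Asymptotic velocities of bubbles]{Asymptotic velocities of bubbles for the energy critical Wave Maps equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a smooth finite energy wave map from $\R^{2+1}$ into a closed Riemannian manifold. We prove that the distribution of its energy in the variable $x/t$ converges in continuous time, both at a blow up point and as $t\to\infty$. The limit consists of finitely many point masses, with fixed rest masses and fixed velocities, and a measure on the light cone. No assumption is made on symmetry, on the size of the energy, or on the geometry of the target. The main new ingredient is a unique continuation estimate which is uniform across bubble trees.
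\end{abstract}

\maketitle

\section{Introduction}

Let $\M\subset\R^d$ be a smooth closed Riemannian manifold with second fundamental form $\II$. A wave map into $\M$ is a solution of
\begin{equation}\label{eq:WM}
\Box\phi=\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi),\qquad \Box=-\partial_t^2+\Delta_x,\quad x\in\R^2 .
\end{equation}
Its energy and momentum densities are $e=\frac12(|\phi_t|^2+|\nabla\phi|^2)$ and $\mathbf p=-\phi_t\cdot\nabla\phi$, and the energy $E=\int e\,dx$ is conserved. We treat smooth solutions on $\mathbb I\times\R^2$ as $t\to t_*$ in two situations:
\[
\mathbb I=(0,1],\ t_*=0,\qquad\text{or}\qquad \mathbb I=[1,\infty),\ t_*=\infty .
\]
After a translation, a rescaling and a time reversal, the first one covers every point at which a solution first blows up.

For equivariant maps into $\mathbb S^2$, the soliton resolution theorem \cite{JL,DKMM} decomposes every solution into concentric bubbles and radiation. The construction of Jendrej and Krieger \cite{JK} shows that several bubbles can collapse at once. Without symmetry the bubbles can also travel, and soliton resolution predicts that each of them acquires a limiting velocity. For large energies, the available results describe the solution only along a specially chosen sequence of times. They leave open that bubbles collide or split infinitely often, or that their velocities drift without converging.

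We prove that, on the scale of the light cone, none of this happens.

\begin{thm}\label{thm:Main}
Let $\phi:\mathbb I\times\R^2\to\M$ be a smooth wave map of finite energy. There exist an integer $J\ge0$, distinct velocities $v_1,\dots,v_J$ in the open unit disc, masses $m_1,\dots,m_J>0$, and a finite measure $\mu\geq 0$ on the unit circle, such that for every $\chi\in C_c(\R^2)$
\begin{equation}\label{eq:main}
\lim_{t\to t_*}\int\chi\Big(\frac xt\Big)(e,\mathbf p)(t,x)\,dx
=\sum_{j=1}^J\frac{m_j\,(1,v_j)}{\sqrt{1-|v_j|^2}}\,\chi(v_j)+\int(1,\xi)\chi(\xi)\,d\mu(\xi).
\end{equation}
Moreover, for every $\gamma<1$, and every compact $Z\subset\R^2$ which avoids the $v_j$ and the unit circle,
\begin{equation}\label{eq:mainint}
\int_{\mathbb I}\int_{|x|<\gamma t}\Big|\phi_t+\frac xt\cdot\nabla\phi\Big|^2dx\,\frac{dt}t
+\int_{\mathbb I}\int_{x/t\in Z}e\,dx\,\frac{dt}t<\infty .
\end{equation}
\end{thm}

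Thus the energy of a wave map has a unique tangent cone at each singular point and at infinity. The $v_j$ are exactly the velocities of the bubbles, in the following sense. A \emph{soliton with velocity $v$} is the Lorentz transform, with velocity $v$, of a non-constant finite energy harmonic map $\R^2\to\M$.

\begin{cor}\label{cor:bubbles}
There is a set $\mathcal B\subset\mathbb I$ with $\int_{\mathcal B}dt/t<\infty$ such that the following holds whenever $t_n\to t_*$ and $t_n\notin\mathcal B$. Consider rescalings
\[
\psi_n(t,x)=\phi(t_n+\lambda_nt,\,x_n+\lambda_nx),\qquad \lambda_n/t_n\to0,\quad x_n/t_n\to v,\quad |v|<1 .
\]
If $\psi_n$ has a non-constant weak limit in $H^1_{loc}$, then $v$ is one of the $v_j$ and the limit is a soliton with velocity $v_j$. Conversely, for each $j$ such a soliton arises along a subsequence, for suitable $x_n,\lambda_n$.
\end{cor}

Theorem~\ref{thm:Main} is the part of the soliton resolution conjecture which is visible on the scale $|x|\sim t$. It is not the whole conjecture. We do not decompose the solution in the energy norm near each ray $x=v_jt$, and we do not prove that $\mu=0$ when $t_*=0$. When $\M$ is a round sphere, one can evaluate the limit \eqref{eq:main} along the sequence of times found by Grinis \cite{Gr}. This shows that each $m_j$ is a sum of energies of harmonic spheres, so that $m_j\in4\pi\mathbb N$ for $\mathbb S^2$. Our proof uses no such quantization, and no classification or non-degeneracy of harmonic maps.

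\subsection{Known results without symmetry}
Small energy regularity is due to Tao \cite{Tao} and Tataru \cite{Tat}. Sterbenz and Tataru \cite{ST1,ST2} proved that a solution which blows up, or fails to scatter, produces a soliton along a sequence of times. The work closest to ours is \cite{Gr}. For sphere targets it shows that, along a well chosen sequence, the energy inside the cone concentrates on finitely many timelike rays and is carried by solitons. Lemma~\ref{lem:quiet} below follows \cite{ST2,Gr}. A continuous time result with a fixed velocity was obtained by Duyckaerts, Jia, Kenig and Merle \cite{DJKM}, for blow up solutions into $\mathbb S^2$ with energy slightly above that of one bubble. To our knowledge, Theorem~\ref{thm:Main} is new at larger energies already for $\mathbb S^2$.

\subsection{Other related results}
Blow up with one bubble was constructed in \cite{KST,RS,RR}; see \cite{HS} for other targets. Following \cite{JK}, equivariant trees with any number of bubbles were constructed in finite time in \cite{KP} and in infinite time in \cite{HK}. For the non-radial focusing wave equation, resolution along a sequence of times is proved in \cite{DJKM2}, and decompositions with fixed velocities are studied in \cite{Conf}. The \emph{shapes} of bubbles need not converge: see \cite{EM} for wave maps and \cite{CHS} for the focusing equation. Our use of convex homogeneous multipliers is borrowed from $N$-body scattering theory \cite{Graf,Yaf,Der}, where the analogue of \eqref{eq:main} is the existence of the asymptotic velocity.

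\subsection{Notation}
Implicit constants may depend on $\M$ and $E$. We write $\partial=\nabla_{t,x}$, $r=|x|$, $\xi=x/t$, $a=|\xi|$, $s=\log t$ and $\rho=\sqrt{t^2-r^2}$. We use the vector fields
\[
S=t\partial_t+x\cdot\nabla,\quad X=S/\rho,\quad \Omega_i=t\partial_i+x_i\partial_t,\quad L=\partial_t+\partial_r,\quad \uL=\partial_t-\partial_r .
\]
Rescaled solutions are $\phi^{(\lambda)}(t,x)=\phi(\lambda t,\lambda x)$. Finally,
\[
\E(Z;t)=\int_{x/t\in Z}e\,dx,\qquad D_\gamma(t)=t^{-2}\int_{r<\gamma t}|S\phi|^2dx,
\]
and $\E(\gamma,\gamma';t)$ corresponds to $Z=\{\gamma<a<\gamma'\}$. Functions of $t$ are also regarded as functions of $s$.

\section{Strategy behind the proof}

The multiplier $X$ formally shows that the total rest mass inside the cone decreases, at the rate $\int|X\phi|^2/\rho$. This field is singular on the cone. Truncating it produces an error of the size of the energy in an annulus $\gamma<a<\gamma'$, and this energy is not known to be integrable in $\log t$. This is why earlier arguments select a sequence of times. We proceed as follows.

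\begin{itemize}
\item We describe the limits of rescalings of $\phi$. Any rescaling which is not close to self-similar costs a definite amount of rest mass (Section~\ref{sec:limits}).
\item We bound the energy between the bubbles \emph{linearly} by $\|S\phi\|^2$ and the energy in a surrounding annulus (Section~\ref{sec:UC}). The Carleman weight is the logarithmic potential of the energy density itself. It vanishes at each bubble to an order bounded in terms of $E$.
\item We replace $X$ by the gradient of a convex function which is smooth across the cone. As long as the solution is nearly self-similar, the resulting functional decreases and its decrease controls the energy in the annulus (Section~\ref{sec:mono}).
\item Consequently the mass lost in the first step cannot be regained. The solution becomes self-similar in continuous time, and the forces between clusters of bubbles are integrable (Section~\ref{sec:end}).
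\end{itemize}

\section{Technical preparations: energy identities and null form bounds}

\subsection{Energy identities}
Let $\Q=\partial^\alpha\phi\cdot\partial_\alpha\phi$, and let $T_{\alpha\beta}=\partial_\alpha\phi\cdot\partial_\beta\phi-\frac12\eta_{\alpha\beta}\Q$, where $\eta_{\alpha\beta}$ is the Minkowski metric. This tensor is divergence free. For a smooth field $Y$ with compact support in $x$,
\begin{equation}\label{eq:mult}
-\frac d{dt}\int T(\partial_t,Y)\,dx=\int\K^Y dx,\qquad \K^Y=T_{\alpha\beta}\partial^\alpha Y^\beta .
\end{equation}
In particular $\int T(\partial_t,Y)dx$ is locally Lipschitz in $t$, with a constant depending only on $Y$ and $E$. Put $|\partial_{tan}\phi|^2=|L\phi|^2+r^{-2}|\phi_\theta|^2=2T(\partial_t,L)$. The energy flux through each cone $t-r=\mathrm{const}$ is at most $E$, so
\begin{equation}\label{eq:flux}
\iint_{c<t-r<c'}|\partial_{tan}\phi|^2dx\,dt\le2E(c'-c).
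\end{equation}
Differentiating $\int(1-t/r)_+e\,dx$ and using $|\mathbf p|\le e$ gives
\begin{equation}\label{eq:ext}
\int_{\mathbb I}\X(t)\frac{dt}t\le E,\qquad \X(t):=\int_{r>t}\Big(1-\frac tr\Big)\frac tr\,e\,dx .
\end{equation}
With the Lipschitz bound, this implies that $\E(Z;t)\to0$ as $t\to t_*$ for compact $Z\subset\{a>1\}$. Hence also $\X(t)\to0$.

For a smooth function $g(\xi)$, let $Y_g=(\xi\cdot\nabla g-g)\partial_t+\nabla g\cdot\nabla_x$ be the Minkowski gradient of $tg(x/t)$. Computing the Hessian of this function, we find
\begin{equation}\label{eq:hess}
t^3\K^{Y_g}=H_g[\phi]-\tfrac12h_g\,t^2\Q,\qquad
H_g[\phi]=g_{ij}\,\Omega_i\phi\cdot\Omega_j\phi,\quad h_g=\Delta g-g_{ij}\xi_i\xi_j .
\end{equation}
For $g=-\sqrt{1-a^2}$ we have $Y_g=X$ and $\K^X=|X\phi|^2/\rho$.

Inside the cone we also use the coordinates $\tau=\log\rho$ and $z$ in the unit disc, where $\xi=2z/(1+|z|^2)$. Then $S=\partial_\tau$, and the metric is $e^{2\tau}(-d\tau^2+\Gamma^2|dz|^2)$ with $\Gamma=2/(1-|z|^2)$. Setting $e_H=\frac12(\Gamma^2|\phi_\tau|^2+|\nabla_z\phi|^2)$, we have
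\begin{equation}\label{eq:hyp}
\Delta_z\phi-\Gamma^2(\phi_{\tau\tau}+\phi_\tau)=O(e_H),\qquad
\partial_\tau e_H+\Gamma^2|\phi_\tau|^2=\mathrm{div}_z(\phi_\tau\cdot\nabla_z\phi).
\end{equation}

\subsection{Results of Sterbenz and Tataru}
We use the following facts. Here $P_k$ are the spatial Littlewood--Paley projections. The norm $\mathsf S$ is the space-time norm of \cite{ST1}, which dominates $\|\partial\,\cdot\|_{L^\infty L^2}$.

\smallskip
\noindent\textbf{(F1)} (\cite[Theorems 1.3 and 4.1]{ST1}.) Let $\psi$ be a smooth wave map on $[t_1,t_2)\times\R^2$, with data constant outside a compact set and energy at most $E'$. Suppose it is \emph{energy dispersed}, meaning that $\sup_k\|P_k\psi\|_{L^\infty}\le\epsilon(E')$ for a certain $\epsilon(E')>0$. Then $\psi$ extends smoothly past $t_2$. If $\|\partial P_k\psi(t_1)\|_{L^2}\le c_k$, where $c\in\ell^2$ and $c_j\le2^{\delta_0|j-k|}c_k$, then $\|P_k\psi\|_{\mathsf S}\lesssim_{E'}c_k$. The constant $\delta_0>0$ is universal. By Bernstein's inequality, maps of small energy are energy dispersed.

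\smallskip
\noindent\textbf{(F2)} (\cite[Proposition 2.3]{ST1}.) For some $0<\delta_1<\frac14$ and all $k_1\ge k_2$,
\[
\|P_k(\partial^\alpha P_{k_1}f\,\partial_\alpha P_{k_2}f')\|_{L^2L^2}
\lesssim2^{\frac{k_2}2}2^{-(\frac12+\delta_1)(k_1-k)}\|P_{k_1}f\|_{\mathsf S}\|P_{k_2}f'\|_{\mathsf S}.
\]

\noindent\textbf{(F3)} (\cite[Proposition 5.1]{ST2}.) Let $\psi_n$ be wave maps of sufficiently small energy on a space-time cube, with $Y\psi_n\to0$ in $L^2$ for a smooth timelike field $Y$. Then a subsequence converges in $H^1$, on the concentric cube of one third the size, to a wave map annihilated by $Y$.

\smallskip
\noindent\textbf{(F4)} (\cite[Section 4]{ST2}, based on \cite{Qing,Lem}.) A harmonic map $Q$ from the unit disc to $\M$ with $\int|\nabla Q|^2(1-|z|)^{-1}dz<\infty$ is constant.

\smallskip
Weakly harmonic maps of finite energy in two dimensions are smooth \cite{Hel}. We also use the usual \emph{truncation of data}. Suppose that smooth data have small energy $e_0$ on $\{R<r<R'\}$. Then they can be modified in $\{r<R'\}$ so that their energy there is $\lesssim_{R'/R}e_0$. Likewise, they can be modified in $\{r>R\}$ so that they have energy $\lesssim_{R'/R} e_0$ there and are constant for $r>R'$. To do this, choose a circle on which the angular derivative is $O(e_0^{1/2})$ in $L^2(d\theta)$, interpolate to a constant in a chart, and smooth the result.

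Fix $\sigma>0$ with $2\sigma<\min(\delta_0,\delta_1)$.

\begin{lem}\label{lem:null}
Let $\psi$ be as in (F1), and let $M=\|\partial\psi(t_1)\|_{\dot H^{-\sigma}}$. Then
\[
\|\partial\psi\|_{L^\infty\dot H^{-\sigma}}\lesssim_{E'}M,\qquad
\|\partial^\alpha\psi^b\partial_\alpha\psi^c\|_{L^2H^{-3/4}}\lesssim_{E'}M^2\quad(1\le b,c\le d),
\]
with constants independent of the time interval.
\end{lem}

\begin{proof}
Take $c_k=\sup_j2^{-2\sigma|j-k|}\|\partial P_j\psi(t_1)\|_{L^2}$. Then $\sum2^{-2\sigma k}c_k^2\lesssim M^2$, which gives the first bound. Now use (F2) and sum over $k\le k_1+3$ with the weight $(1+2^k)^{-3/4}$. The second norm is bounded by
\[
M^2\sum_{k_2\le k_1}2^{\frac{k_2}2}\min\big(1,2^{-(\frac12+\delta_1)k_1}\big)2^{\sigma(k_1+k_2)}\lesssim M^2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:ball}
Let $\mathbf B$ be a space-time ball of radius $\varrho$, and suppose that $e_0=\varrho^{-1}\int_{10\mathbf B}|\partial\phi|^2$ is small. If $\chi\in C_c^\infty(\mathbf B)$ and $|\partial^k\chi|\lesssim\varrho^{-k}$ for $k\le2$, then
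\[
\Big|\int\chi\Q\Big|\lesssim\varrho^{-2}\inf_{c\in\R^d}\int_{\mathbf B}|\phi-c|^2+\varrho\,e_0^{3/2}.
\]
\end{lem}

\begin{proof}
By scaling, let $\mathbf B$ be the unit ball centered at the origin. The energy in $\{r<4\}$ at time $0$ is $O(e_0)$. Truncate the data in $\{2<r<4\}$. The new solution equals $\phi$ on $\mathbf B$, and Lemma~\ref{lem:null} applies to it in both time directions with $M^2\lesssim e_0$. Let $c$ be the mean of $\phi$ on $\mathbf B$, and write
\[
\int\chi\Q=\frac12\int(\Box\chi)|\phi-c|^2-\int\chi(\phi-c)\cdot\Box\phi .
\]
Since $\|\chi(\phi-c)\cdot\II(\phi)\|_{L^\infty H^1}\lesssim e_0^{1/2}$, the last term is $O(e_0^{3/2})$.
\end{proof}

\section{Limits of rescaled solutions}\label{sec:limits}

Fix $0\le b\in C_c^\infty((1,2))$ with $\int b\,dt/t=1$. We measure the deviation from self-similarity and the rest mass at scale $\lambda$ by
\[
q(\lambda)=\iint_{r<t}\Big(\frac\rho\lambda\Big)^5\exp\Big({-}\frac t\lambda\Big)\frac{|X\phi|^2}\rho\,dx\,dt,\qquad
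F(\lambda)=\iint_{r<t}b\Big(\frac t\lambda\Big)T(\partial_t,X)\,dx\frac{dt}t .
\]
For $0\le\epsilon\le1$ let $X_\epsilon(t,x)=X(t+\epsilon,x)$. For $t\sim1$ we have $T(\partial_t,X_\epsilon)\lesssim u^{-1/2}|\partial_{tan}\phi|^2+u^{1/2}e$, where $u=t+\epsilon-r$. So \eqref{eq:flux} gives, for every rescaling of $\phi$ and uniformly in $\epsilon$,
\begin{equation}\label{eq:layer}
\iint_{t\sim1,\ 0<t+\epsilon-r<\delta}T(\partial_t,X_\epsilon)\,dx\,dt\lesssim\delta^{1/2}E .
\end{equation}
In particular $0\le F\lesssim E$.

\begin{defn}
A sequence $t_n\to t_*$ is \emph{quiet} if $q(t_n)\to0$.
\end{defn}

Since $|S\phi|^2\le4t^2e$ in the cone, this is equivalent to $S\phi^{(t_n)}\to0$ in $L^2_{loc}(\{r<t\})$. So a quiet sequence remains quiet when it is multiplied by factors bounded above and below.

\begin{lem}\label{lem:quiet}
There are $\epsilon_1>0$ and $\gamma_*<1$ with the following property. Let $t_n$ be quiet and $\phi_n=\phi^{(t_n)}$. Along a subsequence, \eqref{eq:main} holds for $t=t_n$, with some $\mu$ and finitely many $m_j\ge\epsilon_1$ and $|v_j|\le\gamma_*$. Moreover $F(t_n)\to\sum m_j$, and the following limits hold locally uniformly in $t>0$.
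\begin{itemize}
\item[(a)] $\E(Z;tt_n)\to0$ for compact $Z$ avoiding the $v_j$ and the unit circle.
\item[(b)] $\int\chi(\xi)T[\phi_n](\partial_t,X)\,dx\to\sum m_j\chi(v_j)$ for $\chi\in C_c^\infty(\{a<1\})$.
\item[(c)] If $\gamma_*<\gamma<1<\gamma'$, then $\E(\gamma,\gamma';tt_n)$ tends to the total mass $|\mu|$, and $\int_{\gamma<a<\gamma'}|\partial_{tan}\phi_n|^2dx\to0$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:hyp}, along a subsequence $e_H[\phi_n](\tau,z)\,dz$ converges weakly, locally uniformly in $\tau$, to a measure $\nu$ independent of $\tau$. The energy flux through a hyperboloid is at most $E$. As $\partial_\tau\phi_n\to0$, this gives
\begin{equation}\label{eq:nuE}
\int\frac{1+|z|^2}{1-|z|^2}\,d\nu\le E .
\end{equation}
Suppose that $\nu(\{z\})<\epsilon_1$, with $\epsilon_1$ small. After a Lorentz transformation moving $z$ to $0$, (F3) applies on small cubes along the ray through $z$. By \eqref{eq:nuE} there are finitely many remaining points $z_j$, and the corresponding values $v_j$ of $\xi$ satisfy $|v_j|\le\gamma_*(E,\epsilon_1)<1$. Away from these rays, a subsequence converges in $H^1_{loc}$ to a harmonic map $Q(z)$. Points have zero capacity, so $Q$ is harmonic in the whole disc. It is constant by \eqref{eq:nuE} and (F4). Thus $\nu=\sum m_j\delta_{z_j}$ with $m_j\ge\epsilon_1$.

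In the open cone, the weak limit of $T[\phi_n]$ is therefore a symmetric, divergence free, tensor valued measure carried by the rays $x=v_jt$. Test the divergence against cutoffs multiplied by linear functions vanishing on a ray. This shows that on the ray the limit is a multiple of $u_j\otimes u_j$, where $u_j=(1,v_j)/\sqrt{1-|v_j|^2}$. The divergence condition then makes the coefficient a constant times proper time. Evaluating on $(X,X)$ shows that the constant is $m_j$.

By \eqref{eq:ext} there is no energy outside the closed cone. The Lipschitz bound from \eqref{eq:mult} turns these space-time limits into limits at every time. We obtain (a), (b), and the part of \eqref{eq:main} in $\{a<1\}$. By \eqref{eq:mult} and (a), the limit of $\E(\gamma,\gamma';tt_n)$ does not depend on $t$.

Let $\chi\ge0$ be a cutoff supported in $\{a>\gamma_*\}$. The functions $\int\chi(\xi)|\partial_{tan}\phi_n|^2dx$ are locally uniformly Lipschitz. They tend to zero in $L^1_{loc}(dt)$ by (a) and \eqref{eq:flux}. This proves (c), which in turn gives the form of the term on the circle in \eqref{eq:main}. The limit of $F(t_n)$ follows from (b) and \eqref{eq:layer}.
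\end{proof}

\begin{lem}\label{lem:loss}
There is $c_0>0$ with the following property. Let $t_n\to t_*$ and $B_n\to\infty$. Along a subsequence there are quiet sequences $t_n^-<t_n<t_n^+\le B_nt_n$ such that
\[
F(t_n^-)-F(t_n^+)\ge c_0\sup_{[t_n^-,t_n^+]}q-o(1).
\]
\end{lem}

\begin{proof}
Let $\phi_n=\phi^{(t_n)}$. Pass to a subsequence such that all $\partial_\alpha\phi_n\cdot\partial_\beta\phi_n$ converge as measures. By equicontinuity we may also assume that $F(\lambda t_n)\to F_\infty(\lambda)$ and $q(\lambda t_n)\to q_\infty(\lambda)$ locally uniformly. Let $\mathcal D$ be the limit of $\rho^{-1}|X\phi_n|^2dx\,dt$ in the open cone.

The limit of $T[\phi_n]$ is divergence free. It is supported in the closed cone, near which $X_\epsilon$ is smooth for $\epsilon>0$. Apply \eqref{eq:mult}, averaged in time with the weight $b$, to this limit and to $X_\epsilon$, for which $\K^{X_\epsilon}\ge0$. Letting $\epsilon\to0$ with the help of \eqref{eq:layer}, we get
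\[
F_\infty(\lambda_1)-F_\infty(\lambda_2)\ge\mathcal D(\{2\lambda_1<t<\lambda_2\}),\qquad\lambda_1<\lambda_2 .
\]
So $\mathcal D$ has finite mass $|\mathcal D|\le F_\infty(0+)-F_\infty(\infty)$. Next,
\[
q_\infty(\lambda)=\int(\rho/\lambda)^5\exp(-t/\lambda)\,d\mathcal D\le c_0^{-1}|\mathcal D| ,
\]
and $q_\infty(\lambda)\to0$ as $\lambda\to0$ or $\lambda\to\infty$ by dominated convergence. Take $t_n^\pm=A_n^{\pm1}t_n$, where $A_n\to\infty$ sufficiently slowly.
\end{proof}

\section{Unique continuation across bubble trees}\label{sec:UC}

In this section we work in the coordinates $(\tau,z)$. We write $f(B)=\int_Bf\,dz$, and $AB$ for the disc concentric with $B$ and $A$ times as large.

\begin{prop}\label{prop:UC}
Let $0<R_0<R_1<1$ and $E_1>0$. There is $\epsilon>0$ with the following property. Let $\phi$ be a smooth wave map on $\{|\tau|\le2,\ |z|\le R_1\}$, and set
\[
p(z)=\int_{-1}^1e_H\,d\tau,\qquad d(z)=\int_{-2}^2|\phi_\tau|^2d\tau .
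\]
Assume that $\int p\le E_1$. If $B_0$ is a disc with $2B_0\subset\{|z|<R_1\}$ and $p(2B_0)\le\epsilon$, then
\[
p(B_0)\le C\Big(\int_{|z|<R_1}d+\int_{R_0<|z|<R_1}p\Big).
\]
The constant $C$ depends only on $\M,R_0,R_1,E_1$ and the radius of $B_0$.
\end{prop}

No smallness is assumed outside $2B_0$, where $\phi$ may contain any configuration of bubbles.

\begin{proof}
Extend $p$ and $d$ by zero, and put $\tilde d=d+p\mathbf 1_{|z|>R_0}$. In this proof, constants implicit in $\lesssim$ do not depend on $\epsilon$, while those called $C$ may. Let $\bar\phi(z)$ be the average of $\phi$ in $\tau$ against a bump function supported in $(-1,1)$, and let $\psi=\partial_z\bar\phi$. Averaging \eqref{eq:hyp} and integrating by parts in $\tau$, we get
\begin{equation}\label{eq:dbar}
|\partial_{\bar z}\psi|\lesssim p+d^{1/2},\qquad|\psi|^2\lesssim p .
\end{equation}

\textbf{Step 1}: \emph{A reverse inequality on discs of small energy.} There is a constant $A\ge2$ such that, if $B$ has small radius $\varrho$, $AB\subset\{|z|<R_1\}$ and $p(AB)\le\epsilon$, then
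\begin{equation}\label{eq:cacc}
p(B)\lesssim\varrho^{-2}\Big(\int_{AB}|\psi|\Big)^2+\epsilon^{1/2}p(AB)+\varrho^{-2}d(AB).
\end{equation}
This is trivial if $d(AB)\ge\epsilon\varrho^2$, so assume the opposite. Let $G(\tau)=\int\chi^2e_H\,dz$, where $\chi$ is a cutoff supported in $AB$ and equal to $1$ on $\frac A2B$. By \eqref{eq:hyp}, $|G'|\lesssim G+\varrho^{-2}\int_{AB}|\phi_\tau|^2$. Hence
\[
\sup_{|\tau|\le2}G\lesssim e_1:=p(AB)+\varrho^{-2}d(AB)\le2\epsilon .
\]
Cover $[-1,1]\times B$ by $O(\varrho^{-1})$ space-time balls of radius $\sim\varrho$ with bounded overlap. The constant $A$ is chosen so that their enlargements lie over $\frac A2B$. Apply Lemma~\ref{lem:ball} to each, and recall that $\Q=e^{-2\tau}(\Gamma^{-2}|\nabla_z\phi|^2-|\phi_\tau|^2)$. With $c$ the mean of $\bar\phi$ on $AB$, we obtain
\[
p(B)\lesssim d(AB)+\varrho^{-2}\int_{-2}^2\int_{AB}|\phi-c|^2+e_1^{3/2}.
\]
Finally $\int_{-2}^2|\phi-\bar\phi|^2d\tau\lesssim d$, and $\|\bar\phi-c\|_{L^2(AB)}\lesssim\|\psi\|_{L^1(AB)}$ by the Sobolev inequality. This proves \eqref{eq:cacc}.

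\medskip
\textbf{Step 2}: \emph{Mollification at the scale of the energy.} Let $\delta,\varrho_0>0$ be small compared to $\epsilon$, $\epsilon/E_1$ and $(R_1-R_0)/A$. Define
\[
\varrho(z)=\sup\big\{\varrho\le\varrho_0:\ p\big(B(z,\varrho/\delta)\big)\le\epsilon\big\},\qquad B_z=B(z,\varrho(z)).
\]
This function is positive and $\delta$-Lipschitz. For $f\ge0$ and $1\le\alpha\le8A$ put
\[
[f]_\alpha(z)=\varrho(z)^{-2}f(\alpha B_z),\qquad \bar p=[p]_1,\qquad V=[p]_{4A}.
\]
Let $k$ be a radial mollifier supported in the unit disc, and let $\psi_r(z)=\int\psi(z+ry)k(y)\,dy$. Write $yk(y)=-\nabla k_1(y)$, with $k_1$ supported in the unit disc. Using $\Delta=4\partial_z\partial_{\bar z}$ and integrating by parts,
\[
\partial_r\psi_r(z)=r\int(\Delta\psi)(z+ry)k_1(y)\,dy=O\Big(r^{-2}\int_{B(z,r)}|\partial_{\bar z}\psi|\Big).
\]
Set $\Psi(z)=\chi_0(z)\psi_{\varrho(z)}(z)$, where $\chi_0$ is a fixed cutoff supported in $\{|z|<R_1\}$ and equal to $1$ for $|z|\le\frac12(R_0+R_1)$. Since $\varrho$ is Lipschitz, the last formula and \eqref{eq:dbar} give
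\begin{equation}\label{eq:Psi1}
|\partial_{\bar z}\Psi|^2\lesssim\bar p^2+[\tilde d]_1 .
\end{equation}
If $\chi_0=1$ on $AB_z$, they also give
\[
\int_{AB_z}|\psi-\Psi|\lesssim\varrho\int_{2AB_z}|\partial_{\bar z}\psi|\lesssim\varrho\,p(2AB_z)+\varrho^2d(2AB_z)^{1/2}.
\]
Inserting this in \eqref{eq:cacc}, we find
\begin{equation}\label{eq:Psi2}
\bar p\lesssim[|\Psi|^2]_A+\epsilon^{1/2}[p]_{2A}+\varrho^{-2}[\tilde d]_{2A}.
\end{equation}
At all other points $B_z\subset\{|z|>R_0\}$, so $\bar p\le[\tilde d]_1$. Thus \eqref{eq:Psi2} holds everywhere.

\medskip
\textbf{Step 3}: \emph{The weight.} By Fubini's theorem, $\int V\lesssim E_1$. If $\varrho(z)<\varrho_0$, then $p(\delta^{-1}B_z)=\epsilon$, and Fubini's theorem also gives $V(2\delta^{-1}B_z)\ge c_1\epsilon$ with $c_1>0$ universal. Define
\[
K=\frac{4\pi}{c_1\epsilon},\qquad u(z)=\frac K4|z|^2+\frac K{2\pi}\int\log|z-y|\,V(y)\,dy ,
\]
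so that $\Delta u=K(1+V)$. We claim that for $|z|\le2$
\begin{equation}\label{eq:weight}
e^{2u}\le C\varrho^4,\qquad\varrho|\nabla u|\lesssim1,\qquad\text{and}\quad u\ge-C\ \text{ on }B_0 .
\end{equation}
The function $u$ is bounded above. Where $\varrho<\min(\varrho_0,\delta/2)$, the lower bound for the mass of $V$ gives $u\le C+2\log(2\varrho/\delta)$. This proves the first claim.

On the disc $(4\delta)^{-1}B_z$ the function $\varrho$ is comparable to $\varrho(z)$. There $V\lesssim\epsilon\varrho(z)^{-2}$, and $V$ has mass $\lesssim\epsilon$. Therefore $\varrho|\nabla u|\lesssim K(\varrho_0+\epsilon+\delta E_1)\lesssim1$.

On $\frac32B_0$ the hypothesis bounds $\varrho$ from below. Hence $V\le C$ there, which proves the third claim.

\medskip
\textbf{Step 4}: \emph{The Carleman estimate.} Both $\varrho$ and $e^{2u}$ vary by bounded factors on $8AB_z$. So for $\alpha\le4A$ the operator $[\,\cdot\,]_\alpha$ is bounded on $L^1(e^{2u}dz)$ and $L^2(e^{2u}dz)$, and
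\[
\int[f]_\alpha f'e^{2u}\lesssim\int f[f']_{2\alpha}e^{2u},\qquad\int fe^{2u}\lesssim\int[f]_1e^{2u}.
\]
Moreover $[p]_{2A}\lesssim[\bar p]_{4A}$, $[\bar p]_{2A}\lesssim V$ and $1+\bar p\lesssim\varrho^{-2}$. Multiply \eqref{eq:Psi2} by $(1+\bar p)e^{2u}$ and integrate. With $\Sigma=\int(\bar p+\bar p^2)e^{2u}$, we get
\[
\Sigma\lesssim\int(1+V)|\Psi|^2e^{2u}+\epsilon^{1/2}\Sigma+\int\varrho^{-4}[\tilde d]_{2A}e^{2u}.
\]
We now use the classical inequality (see \cite{Hor})
\[
\int(\Delta u)|\Psi|^2e^{2u}\le2\int|\partial_{\bar z}\Psi|^2e^{2u}.
\]
It holds because $\mathcal L=\partial_{\bar z}-u_{\bar z}$ satisfies $\mathcal L^*\mathcal L-\mathcal L\mathcal L^*=\frac12\Delta u$. Together with \eqref{eq:Psi1}, it bounds the first term on the right by a multiple of $\epsilon\Sigma+\epsilon\int[\tilde d]_1e^{2u}$. For small $\epsilon$ we absorb the terms containing $\Sigma$. By \eqref{eq:weight},
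\[
p(B_0)\le C\int pe^{2u}\le C\Sigma\le C\int[\tilde d]_{2A}\le C\int\tilde d .\qedhere
\]
\end{proof}

\section{The region near the light cone; the main monotonicity estimate}\label{sec:mono}

Fix $\gamma_*<\gamma_0<\gamma_1<\gamma_2<\gamma_3<\gamma_4<1$, and let $\A=\{\gamma_2<a<3\}$. Sobolev norms on $\A$ are restriction norms. The energy near the cone need not be small, so we measure it in a weak norm. Set
\[
W(t)=\big\|\mathbf 1_{\gamma_1<r<2}\,\partial\phi^{(t)}(1,\cdot)\big\|_{\dot H^{-\sigma}},\qquad
\n=\E(\gamma_0,\gamma_1;\cdot)+W^2+D_{\gamma_1},\qquad\bar\n=\n+\X .
\]
Along a quiet sequence, $\partial\phi^{(t_n)}(1,\cdot)\rightharpoonup0$ in $L^2(\gamma_1<r<2)$, and so $W(t_n)\to0$. Define also
\[
\Lambda_\kappa(t)=F(t)-\kappa\,\E(\gamma_0,2;t).
\]
In this section we prove the following.

\begin{prop}\label{prop:mono}
For every $\kappa>0$ there are $\eta(\kappa)>0$ and $C$ with the following property. If $t_n^-\le t_n^+$ are quiet sequences and $q\le\eta(\kappa)$ on $[t_n^-,t_n^+]$, then
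\[
\int_{t_n^-}^{t_n^+}\n(t)\frac{dt}t\le C\big(\Lambda_\kappa(t_n^-)-\Lambda_\kappa(t_n^+)\big)+o(1).
\]
\end{prop}

There is no restriction on the ratio $t_n^+/t_n^-$.

\subsection{Bounds in weak norms}
Let $\n_0=\E(\gamma_0,\gamma_1;\cdot)+W^2+\X$. Then $\n_0\le\bar\n$, and $\n_0\to0$ along quiet sequences. Put
\[
\Theta(t)=\sum_{b,c}\big\|t^2(\partial^\alpha\phi^b\partial_\alpha\phi^c)(t,t\xi)\big\|_{H^{-3/4}_\xi(\A)}.
\]

\begin{lem}\label{lem:cut}
Let $R\ge2$ and $\gamma^R=1-(1-\gamma_1)/R$. If $q(t)$ is small enough and $t$ is close enough to $t_*$, depending on $R$, then
\begin{align}
W(Rt)^2&\le C_0R^{-2\sigma}W(t)^2+C_R\big(\E(\gamma_0,\gamma_1;t)+\X(t)+\E(\gamma_1,\gamma^R;Rt)\big),\label{eq:W}\\
\int_t^{(1+\gamma_2-\gamma_1)t}\Theta^2\,\frac{dt'}{t'}&\le C_R\,\n_0(t)^2 .\label{eq:Theta}
\end{align}
The constant $C_0$ is independent of $R$.
\end{lem}

\begin{proof}
It suffices to prove this for large $n$ along a quiet sequence as in Lemma~\ref{lem:quiet}. Truncate the data of $\phi_n$ at time $1$ in $\{\gamma_0<r<\gamma_1\}$ and in $\{4R<r<8R\}$, keeping the part in between. Let $\psi_n$ be the resulting solution. As long as it exists and $t\le R$, it equals $\phi_n$ on
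\[
\{\gamma_1+t-1\le r\le4R-t+1\}.
\]
By Lemma~\ref{lem:quiet}, the energy in this region is $|\mu|+o(1)$, and so is the total energy of $\psi_n$. Hence, uniformly in $t$,
\[
\nabla\psi_n(t)=\frac xr\,G_n(t)+o_{L^2}(1),
\]
where $G_n(t)$ is bounded in $L^2$ and supported in $\{|r-t|\le o(1)\}$.

We claim that $\sup_k\|P_k\psi_n\|_{L^\infty}\to0$. Otherwise, for some times $t'_n$, points $x_n$ and integers $k_n$, the gradients of $\psi_n(t_n',x_n+2^{-k_n}y)$ have a non-zero weak limit in $L^2(dy)$. If $k_n$ is bounded above, this is impossible, because the rescaled supports of $G_n$ have measure tending to zero. If $k_n\to\infty$, the limit is a curl free $L^2$ field parallel to a fixed vector, and such a field vanishes. This proves the claim.

By (F1), $\psi_n$ exists on $[1,R]$, and Lemma~\ref{lem:null} applies with $E'=E+1$ and
\[
M^2\le2W(t_n)^2+C_R\big(\E(\gamma_0,\gamma_1;t_n)+\X(t_n)\big).
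\]
The region where $\psi_n=\phi_n$ contains $\{\xi\in\A,\ 1\le t\le1+\gamma_2-\gamma_1\}$. This gives \eqref{eq:Theta}.

At time $R$, split $\{\gamma_1<a<2\}$ at $a=\gamma^R$. We estimate the inner part in $L^2$. On the outer part $\phi_n=\psi_n$. Characteristic functions of discs are uniformly bounded multipliers on $\dot H^{-\sigma}$, since $\sigma<\frac12$. After rescaling, the outer part therefore contributes $O(R^{-\sigma}M)$ to $W(Rt_n)$. This gives \eqref{eq:W}.
\end{proof}

In the coordinates $(s,\xi)$ we have $S=\partial_s$ and
\[
t^2\Box=\PP:=-(\partial_s-\xi\cdot\nabla)^2+(\partial_s-\xi\cdot\nabla)+\Delta_\xi .
\]
Let $c(s)$ be the average of $\phi$ in $\xi$ against a bump function supported in $\{2<a<3\}$, and let $w=\phi-c(s)$. Clearly $|c'|^2\lesssim\X$. Pairing \eqref{eq:WM} with the bump function gives $|c''|^2\lesssim\X$. At each time we then have
\begin{equation}\label{eq:w}
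\begin{gathered}
\|w\|_{H^{1-\sigma}(\A)}^2+\|\partial_sw\|_{H^{-\sigma}(\A)}^2\lesssim\n_0,\\
\|w\|_{L^2(1<a<3)}^2\lesssim\X,\qquad\|\PP w\|_{H^{-3}(\A)}^2\lesssim\Theta^2+\X .
\end{gathered}
\end{equation}
The first bound is Poincar\'e's inequality, and the second is its version with the weight $a-1$ on the gradient. The third holds because $\|\chi\II(\phi)\|_{H^1_\xi}\lesssim\|\chi\|_{H^3}$.

\subsection{The linear problem}
Fix $\kappa>0$. Choose a smooth radial function $g$ on $\R^2$, with positive definite Hessian, such that
\[
g=-\sqrt{1-a^2}\ \text{ for }a\le\gamma_3,\qquad g=\kappa\ \text{ for }a=1 .
\]
This is possible because the tangent line to $-\sqrt{1-a^2}$ at $\gamma_3$ is negative at $a=1$. Write $Y,H,h$ for $Y_g,H_g,h_g$. Let $\beta\in C_c^\infty(\A)$ be radial, with $0\le\beta\le1$ and $\beta=1$ for $\gamma_3\le a\le2$. Put $U=\frac14\PP^*(\beta h)$, where the adjoint is taken with respect to $ds\,d\xi$. For $\omega\in\R$ and complex valued $v(\xi)$, define
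\begin{align*}
\mathfrak q_\omega(v)&=\int_{a<1}\beta H[e^{i\omega s}v]\,d\xi-\int U|v|^2d\xi,\\
\|v\|_\omega&=\|v\|_{H^{1-\sigma}(\A)}+|\omega|\,\|v\|_{H^{-\sigma}(\A)},\\
\mathcal R_\omega(v)&=\|\PP(e^{i\omega s}v)\|_{H^{-3}(\A)}+\|v\|_{L^2(1<a<3)} .
\end{align*}

\begin{lem}\label{lem:linear}
For each $\epsilon>0$ there are $C_1,C_2>0$ such that for all $\omega\in\R$ and all smooth $v$
\[
\|v\|_{L^2(\A)}^2\le\epsilon\|v\|_\omega^2+C_1\mathfrak q_\omega(v)+C_2\mathcal R_\omega(v)^2 .
\]
\end{lem}

\begin{proof}
\textbf{Step 1}: \emph{If $0\ne v\in H^{1-\sigma}(\A)$ and $\mathcal R_\omega(v)=0$, then $\mathfrak q_\omega(v)>0$.} The value $+\infty$ is allowed. By rotation invariance, it suffices to treat a single mode $v=y(a)e^{i\ell\theta}$. Then
\[
(1-a^2)y''+\big(a^{-1}+2(i\omega-1)a\big)y'-\big(\ell^2a^{-2}+i\omega(i\omega-1)\big)y=0 .
\]
The indices at $a=1$ are $0$ and $\frac12+i\omega$. The function $y$ vanishes for $a>1$, and it is continuous because $1-\sigma>\frac12$. So for $a<1$ we have $y=(1-a)^{\frac12+i\omega}y_1(a)$, with $y_1$ analytic and $y_1(1)\ne0$. The corresponding free wave is
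\[
f=e^{i\omega s}v=(t-r)^{\frac12+i\omega}\,t^{-\frac12}y_1(r/t)e^{i\ell\theta}.
\]
We regard it as $\R^2$-valued and evaluate all quantities at $t=1$. We have $\Q[f]=\frac12\PP|y|^2$. Integrating this against $\beta h$ by parts gives no boundary terms, since $|y|^2$ and $1-a^2$ vanish at $a=1$. Using \eqref{eq:hess}, and the fact that $Y=X$ for $a\le\gamma_3$, we get
\[
\mathfrak q_\omega(v)=\int_{a<1}\beta\K^Y=\int_{a<1}\beta\K^X+\int_{\gamma_3<a<1}\K^{Y-X}.
\]
The first term on the right is non-negative. The current $T(Y-X,\cdot)$ is homogeneous of degree $-2$. By the divergence theorem, the second term therefore equals
\[
\lim_{a\uparrow1}\int_0^{2\pi}T(\partial_r+a\partial_t,\,Y-X)\,a\,d\theta,\qquad
\partial_r+a\partial_t=\tfrac{1+a}2L-\tfrac{1-a}2\uL .
\]
Here $Y-X=O\big((1-a)^{-1/2}\big)L-\big(\frac\kappa2+o(1)\big)\uL$. Both $T(L,L)=|Lf|^2$ and $T(L,\uL)=r^{-2}|f_\theta|^2$ are $O(1-a)$, while $(1-a)T(\uL,\uL)\to(1+4\omega^2)|y_1(1)|^2$. So the limit is
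\[
2\pi\kappa\big(\tfrac14+\omega^2\big)|y_1(1)|^2>0 .
\]

\textbf{Step 2}: \emph{Compactness.} Suppose that $\|v_n\|_{\omega_n}=1$ and $\mathcal R_{\omega_n}(v_n)\to0$. Along a subsequence, $v_n\to v$ in $L^2$. If $v=0$, then $\liminf\mathfrak q_{\omega_n}(v_n)\ge0$, because $H\ge0$. If $v\ne0$, then $\omega_n$ is bounded, and Step 1 with lower semicontinuity gives $\liminf\mathfrak q_{\omega_n}(v_n)>0$.

Now normalize $\|v\|_\omega=1$. By the above, there are $C_1$ and $\delta>0$ such that $\mathcal R_\omega(v)\le\delta$ and $\|v\|_{L^2}^2\ge\epsilon/2$ imply $C_1\mathfrak q_\omega(v)\ge1$. After decreasing $\delta$, the condition $\mathcal R_\omega(v)\le\delta$ alone implies $C_1\mathfrak q_\omega(v)\ge-\epsilon/2$. This proves the lemma when $\mathcal R_\omega(v)\le\delta$. In the remaining case use $\mathfrak q_\omega(v)\ge-\|U\|_{L^\infty}$ and take $C_2$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mono}}
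Let $\zeta=1$ for $a\le2$ and $\zeta=\beta$ for $a\ge2$. Put $\tilde\Lambda=\int\zeta(\xi)T(\partial_t,Y)\,dx$. The function $\zeta-\beta$ is non-negative and supported where $Y=X$. By \eqref{eq:mult} and \eqref{eq:hess},
\begin{equation}\label{eq:identity}
-\frac{d\tilde\Lambda}{ds}=\int\Big(\frac{\zeta-\beta}{(1-a^2)^{3/2}}|\partial_s\phi|^2+\beta H[\phi]-\frac12\beta h\,t^2\Q\Big)d\xi+O(\X).
\end{equation}
On the cone, $T(\partial_t,Y)=-\kappa e+O(e^{1/2}|\partial_{tan}\phi|)$. Lemma~\ref{lem:quiet} therefore gives
\begin{equation}\label{eq:Lambda}
\tilde\Lambda(tt_n)=\Lambda_\kappa(t_n)+o(1)
\end{equation}
along every quiet sequence, locally uniformly in $t$.

\medskip
\textbf{Step 1}: \emph{Normalization.} Suppose that the proposition is false. Then for each integer $i$ there are $c_i>0$ and quiet sequences $t_n^-\le t_n^+$, with $q\le1/i$ on $[t_n^-,t_n^+]$, such that
\[
\int_{t_n^-}^{t_n^+}\n\frac{dt}t-i\Delta_n\ge c_i,\qquad\Delta_n=\Lambda_\kappa(t_n^-)-\Lambda_\kappa(t_n^+).
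\]
The numbers $N_n=\int_{t_n^-}^{t_n^+}\n\,dt/t+|\Delta_n|$ satisfy $N_n\ge c_i/i$ and $\Delta_n\le N_n/i$.

For each $i$ we choose one very large $n$ and drop it from the notation. Let $I=[\log t^-,\log t^+]$, and let $I^+$ be its neighborhood of radius $i$. The lower bound on $N_n$ does not depend on $n$. Hence, by Lemma~\ref{lem:quiet}, \eqref{eq:ext} and \eqref{eq:Lambda}, we can arrange the following as $i\to\infty$.
\begin{itemize}
\item Every sequence of times with logarithms in $I^+$ is quiet.
\item On each of the two components of $I^+\setminus I$, the function $\tilde\Lambda$ differs from the corresponding value $\Lambda_\kappa(t^\pm)$ by $o(N)$.
\item We have
\begin{equation}\label{eq:ends}
\int_{I^+}\X\,ds+\int_{I^+\setminus I}\big(\n+D_{1-1/i}+\E(\gamma_0,1-1/i;\cdot)\big)ds=o(N).
\end{equation}
\end{itemize}
We will show that $\Delta=o(N)$ and $\int_I\n\,ds=o(N)$. This contradicts the definition of $N$.

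Let $\vartheta(s)$ be a cutoff with uniformly bounded derivatives, equal to $1$ on $I$ and supported within distance $1$ of $I$. We have $\sup_{I^+}\n_0\to0$ and $\int_{I^+}\n_0\lesssim N$. So \eqref{eq:Theta}, together with the Cauchy--Schwarz inequality on each of its time intervals, gives
\begin{equation}\label{eq:Thetaint}
\int_{\mathrm{supp}\,\vartheta}\Theta\,ds\lesssim N,\qquad\int_{\mathrm{supp}\,\vartheta}\Theta^2ds=o(N).
\end{equation}

\medskip
\textbf{Step 2}: \emph{The null form is of lower order.} For every $\chi\in C_c^\infty(\A)$ we claim that
\begin{equation}\label{eq:lower}
\iint\vartheta^2\chi\,t^2\Q\,d\xi\,ds=\frac12\iint(\PP^*\chi)|\vartheta w|^2d\xi\,ds+o(N).
\end{equation}
Indeed,
\[
t^2\Q=\tfrac12\PP|w|^2-w\cdot\PP\phi+w\cdot\PP c-2c'\cdot(\partial_s-\xi\cdot\nabla)w-|c'|^2 .
\]
By \eqref{eq:w}, the last three terms contribute $O\big(\int\vartheta^2(\X\n_0)^{1/2}\big)=o(N)$. By interpolation between $L^2$ and $H^1$, $\|\chi w\cdot\II(\phi)\|_{H^{3/4}}\lesssim\n_0^{1/8}$. So the second term contributes $O\big(\int\vartheta^2\n_0^{1/8}\Theta\big)=o(N)$. In the first term we integrate by parts. Derivatives of $\vartheta$ contribute $o(N)$, by \eqref{eq:w} and \eqref{eq:ends}.

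\medskip
\textbf{Step 3}: \emph{Use of the linear estimate.} Integrate \eqref{eq:identity} against $\vartheta^2$, and use \eqref{eq:lower} with $\chi=\beta h$:
\begin{equation}\label{eq:key}
\iint\vartheta^2\Big(\frac{\zeta-\beta}{(1-a^2)^{3/2}}|\partial_s\phi|^2+\beta H[\phi]\Big)-\iint U|\vartheta w|^2=\Delta+o(N)\le o(N).
\end{equation}
In particular $\iint\vartheta^2\beta H[\phi]\lesssim N$. The difference $\Omega_j(\vartheta w)-\vartheta\Omega_j\phi=\xi_j(\vartheta'w-\vartheta c')$ has squared $L^2$ norm $o(N)$. So we may replace $\vartheta^2H[\phi]$ by $H[\vartheta w]$ in \eqref{eq:key}.

Let $v_\omega$ be the Fourier transform of $\vartheta w$ in $s$. By Plancherel's theorem and \eqref{eq:w}, \eqref{eq:ends}, \eqref{eq:Thetaint}, \eqref{eq:key},
\[
\int\mathfrak q_\omega(v_\omega)\,d\omega\le o(N),\qquad\int\|v_\omega\|_\omega^2\,d\omega\lesssim N,\qquad\int\mathcal R_\omega(v_\omega)^2d\omega=o(N).
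\]
Apply Lemma~\ref{lem:linear} to each component. Since $\epsilon$ there is arbitrary, $\iint_{\R\times\A}|\vartheta w|^2=o(N)$. Returning to \eqref{eq:key}, we see that $\Delta=o(N)$, and that the first integral in \eqref{eq:key} is $o(N)$.

Inside the cone the $\Omega_j$ span the orthogonal complement of $S$. On compact subsets of $\{a<1\}$ we thus have
\begin{equation}\label{eq:frame}
t^2e\lesssim H[\phi]+|\partial_s\phi|^2,\qquad t^2\Q=-(1-a^2)^{-1}|\partial_s\phi|^2+O(H[\phi]).
\end{equation}
Use \eqref{eq:lower} with $\chi\ge0$ supported in $\{\beta>0,\ a<1\}$. It follows that $\int_I\E(Z;\cdot)\,ds=o(N)$ for compact subsets $Z$ of this set. On $\{\beta\le\frac12,\ a<1\}$, \eqref{eq:key} controls $\partial_s\phi$ directly. With \eqref{eq:ends}, we conclude that for every $\gamma\in(\gamma_3,1)$
\begin{equation}\label{eq:outer}
\int_{I^+}\big(D_\gamma+\E(\gamma_3,\gamma;\cdot)\big)ds=o(N).
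\end{equation}

\medskip
\textbf{Step 4}: \emph{Conclusion.} Let $R_0,R_1$ be the values of $|z|$ corresponding to $a=\gamma_3,\gamma_4$. Cover the set corresponding to $\gamma_0\le a\le\gamma_3$ by finitely many discs whose closed doubles lie in $\{\gamma_*<a<\gamma_4\}$. By Lemma~\ref{lem:quiet}(a), for large $i$ Proposition~\ref{prop:UC} applies on these discs to $\phi^{(\lambda)}$, for all $\log\lambda\in I^+$. Integrate its conclusion in $\log\lambda$ over a neighborhood of $I$ of large fixed radius. By Fubini's theorem and \eqref{eq:outer},
\[
\int_I\E(\gamma_0,\gamma_3;\cdot)\,ds\lesssim\int_{I^+}\big(D_{\gamma_4}+\E(\gamma_3,\gamma_4;\cdot)\big)ds=o(N).
\]
Finally fix $R$ with $C_0R^{-2\sigma}\le\frac12$, and integrate \eqref{eq:W} over $I$. The preceding bounds and \eqref{eq:ends} give $\int_IW^2\le\frac12\int_IW^2+o(N)$. Hence $\int_I\n\,ds=o(N)$, which is the desired contradiction.\qed

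\section{Convergence of the velocities and completion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We may assume that $E>0$.

\medskip
\textbf{Step 1}: \emph{We have $q(t)\to0$ as $t\to t_*$.} With the notation of Lemma~\ref{lem:loss} and Proposition~\ref{prop:mono}, let
\[
\eta_0=\eta(1),\qquad\kappa=\min\Big(\frac12,\frac{c_0\eta_0}{2E}\Big),\qquad0<\eta\le\min(\eta_0,\eta(\kappa)).
\]
Suppose that $t_n\to t_*$ and $q(t_n)\ge\eta$, and let $t_n^\pm$ be given by Lemma~\ref{lem:loss}. We claim that along a subsequence
\begin{equation}\label{eq:drop}
\Lambda_\kappa(t_n^-)-\Lambda_\kappa(t_n^+)\ge\tfrac12c_0\eta-o(1).
\end{equation}
If $\sup_{[t_n^-,t_n^+]}q\ge\eta_0$ along a subsequence, the left side is at least $c_0\eta_0-\kappa E-o(1)$, and \eqref{eq:drop} follows. Otherwise Proposition~\ref{prop:mono} gives $\Lambda_1(t_n^-)-\Lambda_1(t_n^+)\ge-o(1)$. Then \eqref{eq:drop} follows from Lemma~\ref{lem:loss} and the identity $\Lambda_\kappa=(1-\kappa)F+\kappa\Lambda_1$.

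Now assume that the closed set $\{q\ge\eta\}$ accumulates at $t_*$. Quiet sequences exist by Lemma~\ref{lem:loss}. Let $\Lambda^*<\infty$ be the supremum of the limits of $\Lambda_\kappa$ along them. Choose a quiet sequence $t_n'$ with $\lim\Lambda_\kappa(t_n')>\Lambda^*-\frac14c_0\eta$.

Let $t_n$ be the largest time below $t_n'$ at which $q\ge\eta$. Then $t_n\to t_*$. Also $B_n=t_n'/t_n\to\infty$, because $t_n'$ is quiet. Take $t_n^\pm$ as above, with $t_n^+\le t_n'$. On $[t_n^+,t_n']$ we have $q\le\eta$, so Proposition~\ref{prop:mono} gives $\Lambda_\kappa(t_n^+)\ge\Lambda_\kappa(t_n')-o(1)$. By \eqref{eq:drop},
\[
\Lambda_\kappa(t_n^-)\ge\Lambda^*+\tfrac14c_0\eta-o(1).
\]
This contradicts the definition of $\Lambda^*$. Since $\eta$ can be arbitrarily small, $q\to0$.

\medskip
\textbf{Step 2}: \emph{Integrability.} Every sequence tending to $t_*$ is now quiet, and $\Lambda_1$ is bounded. So Proposition~\ref{prop:mono} implies that $\n$ is integrable in $s$ near $t_*$. By \eqref{eq:ext} and \eqref{eq:Theta}, so are $\bar\n$ and $\Theta$. Take $\kappa=1$ in \eqref{eq:identity}. Since $\tilde\Lambda$ is bounded, the two non-negative terms there are integrable. Using \eqref{eq:frame} as before, we find that for every $\gamma\in(\gamma_3,1)$
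\begin{equation}\label{eq:L1}
D_\gamma,\quad\E(\gamma_3,\gamma;\cdot),\quad\int\beta H[\phi]\,d\xi,\quad\Theta\qquad\text{are integrable in $s$ near }t_* .
\end{equation}

Proposition~\ref{prop:UC}, used as in Step 4 of the previous section, now has the following consequence. Let $Z\subset\{a\le\gamma_3\}$ be compact, and let $I_n$ be time intervals tending to $t_*$. Suppose that some fixed neighborhood of $Z$ contains none of the points $v_j$ which Lemma~\ref{lem:quiet} associates to sequences of times taken from the $I_n$. Then
\begin{equation}\label{eq:force}
\int_{I_n}\E(Z;t)\frac{dt}t\to0 .
\end{equation}

\medskip
\textbf{Step 3}: \emph{Uniqueness of the masses and velocities.} Let $\nu_t$ be the measure $t^2e(t,t\xi)\,d\xi$ on $\{a\le\gamma_0\}$. It depends continuously on $t$, with respect to a metric $\mathrm{dist}$ inducing weak convergence. By Lemma~\ref{lem:quiet}, each limit point as $t\to t_*$ is a finite sum of atoms of weight at least $\epsilon_1$.

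Let $\nu$ be one limit point, with masses $m_j$ and velocities $v_j$. Choose cutoffs $\chi_j$ with disjoint supports in $\{a<\gamma_0\}$, such that $\chi_j=1$ near a closed disc $\mathcal O_j$ centered at $v_j$. If $\delta$ is small, every limit point within distance $\delta$ of $\nu$ has all its atoms in $\bigcup\mathcal O_j$.

Suppose that $\nu_t$ does not converge to $\nu$. Then, for some such $\delta>0$, there are intervals $I_n$ tending to $t_*$, with endpoints $t_n$ and $t_n'$, such that
\[
\nu_{t_n}\to\nu,\qquad\nu_{t_n'}\to\nu',\qquad\mathrm{dist}(\nu,\nu')=\delta,\qquad\mathrm{dist}(\nu_t,\nu)\le\delta\ \text{ on }I_n .
\]
So \eqref{eq:force} holds with $Z=\mathrm{supp}\,\nabla\chi_j$. Apply \eqref{eq:mult} on $I_n$ to the fields $\chi_j(\xi)\partial_\alpha$ and $\chi_j(\xi)X$. By \eqref{eq:force} and \eqref{eq:L1}, the space-time integrals tend to zero.

Let $m_k'$ and $u_k'$ be the masses and unit timelike vectors of the atoms of $\nu'$ in $\mathcal O_j$. By Lemma~\ref{lem:quiet} we obtain
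\[
\sum_km_k'u_k'=m_ju_j,\qquad\sum_km_k'=m_j .
\]
Taking the Minkowski product of the first relation with $u_j$ gives
\[
\sum_km_k'\big({-}\langle u_k',u_j\rangle-1\big)=0 .
\]
Each bracket is non-negative, and vanishes only if $u_k'=u_j$. Thus $\nu'=\nu$, a contradiction. Hence the $m_j$ and $v_j$ are the same for all sequences. Now \eqref{eq:mainint} follows from \eqref{eq:L1}, \eqref{eq:force} and \eqref{eq:ext}.

\medskip
\textbf{Step 4}: \emph{Uniqueness of $\mu$.} Let $\tilde g\in C_c^\infty(\{\gamma_3<a<2\})$. By \eqref{eq:hess},
\[
\Big|\frac d{ds}\int T(\partial_t,Y_{\tilde g})\,dx\Big|\lesssim_{\tilde g}\int\beta H[\phi]\,d\xi+\Theta .
\]
The right side is integrable, so $\int T(\partial_t,Y_{\tilde g})\,dx$ converges as $t\to t_*$. Along any sequence as in Lemma~\ref{lem:quiet}, its limit is $-\int\tilde g\,d\mu$. Therefore $\mu$ does not depend on the sequence, and \eqref{eq:main} follows.
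\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bubbles}]
Choose $\varpi(s)\geq 1$, tending to infinity as $t\to t_*$, such that $\varpi D_{\gamma_1}\in L^1(ds)$. Let $\mathcal B$ be the set of times at which the Hardy--Littlewood maximal function of $\varpi D_{\gamma_1}$, in the variable $s$, exceeds $1$. It has finite measure in $s$. If $t_n\notin\mathcal B$, the averages of $D_{\gamma_1}$ over intervals of length at most $1$ centered at $\log t_n$ tend to zero uniformly. Therefore, when $v=v_j$,
\[
(\partial_t+v_j\cdot\nabla)\psi_n\to0\quad\text{in }L^2_{loc}(\R^{2+1}).
\]
In the rest frame of $v_j$, the limiting energy measure is then independent of time. As in Lemma~\ref{lem:quiet}, (F3) gives strong convergence away from finitely many lines. So any weak limit is a finite energy harmonic map in that frame. If $v$ is not one of the $v_j$, the limit is constant by \eqref{eq:main}.

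For the converse, fix a small $\epsilon_2>0$. Among the discs centered near $v_jt_n$ which carry energy $\epsilon_2$ at time $t_n$, let $B(x_n,\lambda_n)$ have the smallest radius. By \eqref{eq:main}, $\lambda_n/t_n\to0$ and $x_n/t_n\to v_j$. At time $0$, the map $\psi_n$ has energy $\epsilon_2$ in the unit disc, and for large $n$ at most $\epsilon_2$ in each unit disc of a given compact set. By (F3), a subsequence converges strongly in $H^1_{loc}$ in a slab around $t=0$. The limit is non-constant by the local energy inequality.
\end{proof}

\end{document}
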